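\documentclass[a4paper,12pt]{article}
\usepackage{enumerate,theorem,amsmath,amsfonts,amssymb}
\usepackage[height=22.5cm,width=15cm]{geometry}
\newcommand{\parag}[1]{\paragraph{\sc #1.}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\gd}{\gamma d}
\newcommand{\cqfd}{\hfill$\blacksquare$}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title{Invariance of the $\Gamma$-dimension in families of threefolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parag{Abstract}
We prove that the $\Gamma$-dimension is constant in every smooth family of compact K\"ahler threefolds. This is the three-dimensional case of a conjecture of Campana and Claudon, which was open for threefolds of general type. No assumption is made on the fundamental group. As an application, the $\Gamma$-dimension is constant in a smooth projective family of any dimension as soon as it is at most two for one fiber.

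\parag{AMS Classification} 32 J 27, 32 G 05, 32 J 17, 14 F 35.
\parag{Key words} $\Gamma$-reduction, Shafarevich map, deformations, $L^2$ holomorphic forms.

\tableofcontents

\section{Introduction.}

The object of this article is to prove that the $\Gamma$-dimension does not change in a smooth family of compact K\"ahler threefolds. The $\Gamma$-dimension $\gd(X)$ is the codimension of the largest compact subvariety through a very general point of the universal cover of $X$. It is the dimension of the meromorphic quotient constructed by F.~Campana [Ca.94] and, for projective varieties, by J.~Koll\'ar [K.93].

Koll\'ar asked in [K.95, 18.4] how this quotient varies in families. De Oliveira, Katzarkov and Ramachandran [O.K.R.02] conjectured that the condition $\gd(X)=\dim X$ is open. Campana and Claudon conjectured that $\gd$ is constant in every K\"ahler family [Cl.10, Conjecture 2].

For surfaces the latter conjecture follows from a theorem of Y.-T.~Siu. B.~Claudon [Cl.10] proved it for threefolds which are not of general type. For the remaining threefolds he obtained a conditional openness statement, whose hypothesis on orbifold surfaces is the subject of [C.C.14]. This leaves the possibility that threefolds with $\gd=3$ specialize to a threefold with $\gd=2$. More recently Deng, Mese and Wang [D.M.W.24] proved lower semicontinuity for projective families with linear fundamental group, and constancy when there is an almost faithful reductive representation which is rigid and integral. The preprint [Cl.07] had announced constancy for projective families and for threefolds, but the later article [Cl.10] states it as a conjecture, and so does [D.M.W.24].

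We settle the conjecture in dimension three (theorem \ref{main}). We deduce it in any dimension for projective families having a fiber with $\gd\leq 2$ (theorem \ref{higher}). We use neither linear representations nor holomorphic convexity of the universal cover, which is now known to fail even for surfaces [OAI.26]. We do not prove the full conjecture in dimension four or more.

The problem is to deform the compact curves which cover the universal cover of a threefold with $\gd=2$. They are parametrized by a surface $\tilde S$. Apart from two cases where the fundamental group is explicit, $\tilde S$ carries square integrable holomorphic $2$-forms, and these extend to the nearby threefolds. A mass estimate shows that the kernels of the extended forms are all tangent to a proper foliation. If this foliation has rank one, its leaves are compact. If it has rank two, an obstruction to deforming the curves would impose a linear differential equation on the $2$-forms of $\tilde S$. We exclude such an equation by showing that it produces a proper analytic relation on $\tilde S$ with positive dimensional classes.

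The use of $L^2$ forms to detect compact subvarieties of a covering goes back to M.~Gromov [G.91], and was developed in [Ca.95] and [K.95]. The idea of playing an infinite dimensional space of sections on a covering against a finiteness estimate comes from T.~Napier and M.~Ramachandran [N.R.98]. The obstruction classes we use are those of E.~Horikawa [H.76] and Z.~Ran [R.91]. The extension of $L^2$ forms, proved in the appendix, is close in spirit to [L.R.Y.15].

\section{Square integrable sections on infinite coverings.}

\subsection{The $\Gamma$-reduction.}

A point is {\bf very general} when it avoids a suitable countable union of proper analytic subsets. Let $X$ be a connected compact K\"ahler manifold with universal cover $\tilde X$. By [Ca.94] there is an almost holomorphic fibration $\gamma:X\dashrightarrow\Gamma(X)$, the {\bf $\Gamma$-reduction}, with the following property. An irreducible subvariety through a very general point lies in a fiber of $\gamma$ if and only if the irreducible components of its preimage in $\tilde X$ are compact.

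\begin{defn}
The {\bf $\Gamma$-dimension} of $X$ is $\gd(X):=\dim\Gamma(X)$. A {\bf family} is a proper holomorphic submersion $\pi:\cX\to T$ onto a connected manifold, whose fibers $X_t$ are connected K\"ahler manifolds. It is {\bf projective} when there is a $\pi$-ample line bundle.
\end{defn}

The $\Gamma$-dimension is invariant under finite \'etale covers. We have $\gd(X)\leq p$ as soon as a non empty open set of $\tilde X$ is covered by compact irreducible subvarieties of codimension at most $p$. We shall use the following results; see [Cl.10] for all three.

\begin{thm}[Siu, Claudon]\label{known}
\begin{enumerate}[i)]
\item Each of the conditions $\gd(X)=0$ and $\gd(X)=1$ depends only on $\pi_1(X)$.
\item In a family, $\gd(X_t)$ takes its maximal value at very general $t$.
\item In a family of threefolds with no fiber of general type, $\gd(X_t)$ is constant.
\end{enumerate}
\end{thm}

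\subsection{Jets and compact subvarieties.}

Let an infinite discrete group $\Gamma$ act holomorphically, properly and cocompactly on a connected complex manifold $M$. Let $V$ be an equivariant holomorphic vector bundle, and let $\cH$ be the Hilbert space of its holomorphic sections which are $L^2$ for invariant metrics.

As the action is proper, $\langle\gamma u,v\rangle$ tends to $0$ when $\gamma$ tends to infinity, uniformly for $u,v$ in a compact subset of $\cH$. The same is true in the dual $\cH^*$. In particular $\cH$ is zero or infinite dimensional.

\parag{Notation} For $s\in M$ we denote by $W_k(s)\subset\cH^*$ the finite dimensional space of linear forms which depend only on the $k$-jet at $s$.

\begin{lemma}\label{jets}
Assume that $\dim W_k$ is maximal at $s$. Let $C$ be a germ of smooth curve at $s$ such that $\bigcap_{s'\in C}W_k(s')\neq0$. Then $C$ is contained in a compact analytic subset of $M$.
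\end{lemma}

\parag{Proof}
Put $r:=\dim W_k(s)$. The minors of size $r$ of the jet map $\cH\to J^kV$ generate a coherent $\Gamma$-invariant ideal. Its normalized blow-up $\hat M\to M$ is an isomorphism near $s$. On $\hat M$ the spaces $W_k$ extend to an equivariant holomorphic subbundle $\hat W$ of rank $r$ of $\hat M\times\cH^*$. The set
$$R(s):=\{s'\in\hat M\ /\ \hat W(s')\cap W_k(s)\neq0\}$$
is closed and analytic, being defined by the vanishing of the exterior product of two Pl\"ucker vectors. It contains $C$.

Let $K\subset\hat M$ be a compact set whose translates cover $\hat M$. The unit vectors of $\hat W$ over $K$ form a compact subset of $\cH^*$. If $\gamma K$ meets $R(s)$, then $|\langle\gamma u,v\rangle|=1$ for one such vector $u$ and a unit vector $v\in W_k(s)$. This happens for only finitely many $\gamma$. So $R(s)$ is compact, and its image in $M$ is the required subset. \cqfd

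\bigskip

For the rest of this paragraph we assume that $M$ is a surface, that $V=K_M$, that $\cH\neq0$, and that no compact curve passes through a very general point of $M$.

Let $B\subset M$ be a bidisc with coordinates $x,y$. For $\sigma\in\cH$ put
$$\sigma=g_\sigma\,dy\wedge dx,\qquad G_\sigma(x,y):=\int_0^y g_\sigma(x,v)\,dv.$$
This defines holomorphic maps $g,G:B\to\cH^*$ with $G_y=g$, and $g$ vanishes on no open set.

\begin{cor}\label{principle}
Let $P$ be a linear differential operator with holomorphic coefficients on a connected open set of $B$, and consider a regular foliation of this set by curves. If the values of $Pg$ along each germ of leaf span a finite dimensional space, then $Pg=0$.
\end{cor}

\parag{Proof}
Let $C$ be the germ of leaf at a very general point $s$, and let $U$ be the span of $Pg(C)$. For some $m$, the derivatives of $Pg$ along $C$ of order at most $m$ span $U$ at $s$, and therefore at all nearby points of $C$. So $U\subset W_k(s')$ for these points $s'$ and a fixed $k$. Lemma \ref{jets} gives $U=0$. Thus $Pg$ vanishes on a dense set. \cqfd

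\bigskip

In particular $Pg=0$ whenever $Pg$ satisfies an equation $(\xi+c)Pg=0$, where $\xi$ is a non vanishing vector field and $c$ a function. Indeed $Pg$ then stays in a fixed line along each integral curve of $\xi$.

\begin{prop}\label{pde}
Let $\cL=a\partial_x+b\partial_y+c$ be a non zero operator with holomorphic coefficients on $B$. Then there exists $x_0$ such that the linear map $\sigma\mapsto(\cL G_\sigma)(x_0,\cdot)$ has infinite rank.
\end{prop}

\parag{Proof}
Assume the contrary. Then $u:=\cL G$ spans a finite dimensional space along each curve $x=$ constant. This property is preserved by $\partial_y$ and by multiplication by functions. We shrink the open set freely, so that each function by which we divide has no zero.

Suppose first that $a=0$. If $c=0$, then $u=bg$, and corollary \ref{principle} gives $g=0$. If $c\neq0$, the corollary applies to $(u/c)_y=g+(bg/c)_y$, which must vanish. This is a non trivial ordinary differential equation for $g$, so again $g=0$.

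So we may assume $a=1$. Put $Qg:=g_x+(bg)_y+cg$. Then
$$u_y=Qg+c_yG.$$
If $c_y=0$, the corollary gives $Qg=0$, and then $g=0$.

If $c_y\neq0$, put $H:=-Qg/c_y$, which is obtained from $g$ by a differential operator. The corollary applies to $(u_y/c_y)_y=g-H_y$, so $H_y=g$. Consequently
$$(\cL H)_y=Qg+c_yH=0.$$
The corollary now gives $\cL H=0$, and one more application gives $H=0$. Hence $g=H_y=0$. In every case we have a contradiction. \cqfd

\subsection{A mass estimate.}

\begin{prop}\label{mass}
Let $X$ be a projective threefold with infinite fundamental group, and let $\eta_1,\dots,\eta_r$ be $L^2$ holomorphic $2$-forms on $\tilde X$. Neither of the following can happen near a point $z\in\tilde X$:
\begin{enumerate}[i)]
\item the $\eta_i$ generate $\Omega^2$;
\item the $\eta_i$ generate $\alpha\wedge\Omega^1$, where $\alpha$ is a holomorphic $1$-form such that $\alpha\wedge d\alpha$ does not vanish at $z$.
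\end{enumerate}
\end{prop}

\parag{Proof}
On a complete K\"ahler manifold, $L^2$ holomorphic forms are closed [G.91]. So $T:=\sum\eta_i\wedge\bar\eta_i$ is a closed, positive and integrable $(2,2)$-form.

Take a line bundle $A$ on $X$ with positive curvature form $\Theta$, ample enough for its pull-back to have a non zero $L^2$ holomorphic section. The space of such sections is then infinite dimensional. Let $e\neq0$ be one of them, with divisor $Z$. By the Cauchy estimates, $e$ and $\nabla e$ are bounded. So for $\varepsilon>0$ the function $\varphi_\varepsilon:=\log(|e|^2+\varepsilon)$ has bounded gradient. We normalize $dd^c$ so that $\Theta+dd^c\log|e|^2=[Z]$; then $\Theta+dd^c\varphi_\varepsilon\geq0$.

Stokes' formula, with cut-off functions whose gradients tend uniformly to $0$, gives
$$\int_{\tilde X}(\Theta+dd^c\varphi_\varepsilon)\wedge T=\int_{\tilde X}\Theta\wedge T.$$
Letting $\varepsilon\to0$ we obtain
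\begin{equation}\label{bound}
\int_ZT\leq\int_{\tilde X}\Theta\wedge T,
\end{equation}
and the right hand side is finite and independent of $e$.

In case i) the form $T$ is strictly positive near $z$. So (\ref{bound}) bounds the volume of $Z$ in a fixed ball centered at $z$.

In case ii) let $\chi$ be a real cut-off function equal to $1$ near $z$, with small support. Stokes' formula on $Z$ gives
$$\int_Z\chi^2\,d\alpha\wedge d\bar\alpha=-2\int_Z\chi\,\partial\chi\wedge\alpha\wedge d\bar\alpha .$$
The Cauchy--Schwarz inequality then yields
$$\int_Z\chi^2\,d\alpha\wedge d\bar\alpha\leq4\int_Z(\partial\chi\wedge\alpha)\wedge\overline{(\partial\chi\wedge\alpha)}\leq C\int_ZT,$$
with $C$ independent of $Z$. As $d\alpha$ and $\alpha\wedge\Omega^1$ generate $\Omega^2$ near $z$, the volume of $Z$ in a fixed ball is again bounded.

In both cases Lelong's inequality bounds the vanishing order of $e$ at $z$ independently of $e$. This is impossible in an infinite dimensional space of sections. \cqfd

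\section{Manifolds of $\Gamma$-dimension two.}

\subsection{The base of the $\Gamma$-reduction.}\label{base}

Let $X$ be a projective manifold with $\gd(X)=2$, and put $\Gamma:=\pi_1(X)$. The fundamental group of a general fiber of $\gamma$ has as image a finite normal subgroup $K$ of $\Gamma$. Put $\bar\Gamma:=\Gamma/K$.

Choose a smooth projective model $S$ of $\Gamma(X)$ and an open set $S^0$, with normal crossing complement, over which $\gamma$ is a proper submersion. We have a surjection $\pi_1(S^0)\to\bar\Gamma$. A small loop around a component of $S\setminus S^0$ has finite order in $\bar\Gamma$. Indeed a power of it lifts to a small loop around a divisor in a smooth model of $X$.

So the $\bar\Gamma$-covering of $S^0$ extends to a normal branched covering of $S$. Let $\tilde S$ be an equivariant resolution of this covering. It has the following properties.
\begin{itemize}
\item The group $\bar\Gamma$ acts properly on $\tilde S$, with projective quotient.
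\item There is an equivariant meromorphic map $f:\tilde X\dashrightarrow\tilde S$. Over a dense open set it is a proper submersion with connected fibers.
\item No compact curve passes through a very general point of $\tilde S$.
\end{itemize}
For the last property, note that $f$ becomes a proper map on an equivariant modification of $\tilde X$. Such a curve would therefore give a compact hypersurface through a very general point of $\tilde X$.

We denote by $\Pi_g$ the fundamental group of a compact curve of genus $g$.

\begin{prop}\label{trichotomy}
One of the following holds:
\begin{enumerate}[i)]
\item $\tilde S$ carries a non zero $L^2$ holomorphic $2$-form;
\item $\Gamma$ is virtually polycyclic;
\item a subgroup of finite index of $\Gamma$ surjects onto some $\Pi_g$, $g\geq2$, with kernel free abelian of rank at most $2$.
\end{enumerate}
\end{prop}

We use three known facts on a projective klt surface $(S,\Delta)$ whose boundary has coefficients of the form $1-1/m$.
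\begin{itemize}
\item Its local orbifold fundamental groups are finite. Its orbifold fundamental group is virtually abelian if $-(K_S+\Delta)$ is ample or numerically trivial [C.C.14].
\item If $K_S+\Delta$ is nef, it is semi-ample [F.84].
\item If $K_S+\Delta$ is nef and big, the orbifold Chern numbers satisfy $0<c_1^2\leq3c_2$ [K.N.S.89].
\end{itemize}

\parag{Proof}
Let now $S:=\tilde S/\bar\Gamma$, with its branch divisor $\Delta$. The pair is klt, and $K_S+\Delta$ pulls back to $K_{\tilde S}$. We run the minimal model program for this pair.

Suppose that a step contracts a curve $C$. By finiteness of the local orbifold group, each connected component of the preimage of $C$ in $\tilde S$ is compact, with negative definite intersection form. Its irreducible components have negative canonical degree, so they are $(-1)$-curves. Two of them cannot meet, by negative definiteness. Thus the step lifts to an equivariant contraction of disjoint $(-1)$-curves. This keeps $\tilde S$ smooth and does not change its $L^2$ holomorphic $2$-forms. So we may assume that $K_S+\Delta$ is nef or that $(S,\Delta)$ is a Mori fiber space.

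Assume that $K_S+\Delta$ is nef and big. The $L^2$ index theorem for proper cocompact actions ([A.76], [W.14]) gives
$$h^{0,0}_{(2)}-h^{0,1}_{(2)}+h^{0,2}_{(2)}=(c_1^2+c_2)/12>0.$$
An $L^2$ holomorphic function on $\tilde S$ tends to $0$ at infinity, so it vanishes. Hence $h^{0,2}_{(2)}>0$, and i) follows by Serre duality.

If $-(K_S+\Delta)$ is ample or numerically trivial, then $\bar\Gamma$ is virtually abelian, and ii) holds.

In the remaining cases $S$ has a fibration onto a curve $C$, and $K_S+\Delta$ has degree $\leq0$ on its general fiber. The orbifold group of this fiber is finite or virtually $\mathbb Z^2$. Let $N\subset\Gamma$ be the image of the fundamental group of a general fiber of the induced fibration of a smooth model of $X$ onto $C$. Then $N$ is normal and virtually abelian of rank at most $2$, and $\Gamma/N$ is the fundamental group of an orbifold structure on $C$.

If $\Gamma/N$ is finite or virtually $\mathbb Z^2$, we obtain ii). Otherwise choose a characteristic free abelian subgroup $N_0$ of finite index in $N$. An extension of a surface group by a finite group is virtually a surface group. So $\Gamma/N_0$ contains some $\Pi_g$, $g\geq2$, with finite index. This is iii). \cqfd

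\subsection{The two explicit cases.}

\begin{prop}\label{explicit}
Let $X$ and $X'$ be homotopy equivalent projective manifolds with $\gd(X)=2$. If $\pi_1(X)$ satisfies condition ii) or iii) of proposition \ref{trichotomy}, then $\gd(X')\leq2$.
\end{prop}

\parag{Proof}
We may pass to corresponding finite \'etale covers.

In case ii) the group is virtually nilpotent [A.N.99], so we may assume that it is nilpotent. The $\Gamma$-reduction is then the Stein factorization of the Albanese map [Ka.97]. The dimension of the Albanese image is a homotopy invariant [Cat.91], so $\gd(X')=2$.

In case iii) we have an exact sequence $1\to N\to\pi_1(X')\to\Pi_g\to1$, with $N$ free abelian of rank at most $2$. As $N$ is finitely generated, this sequence is induced by a fibration $p:X'\to C$ onto a curve of genus $g$, and the fundamental group of a general fiber $Y$ surjects onto $N$ [Cat.03]. We claim that
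$$L:=\mathrm{Hom}(N,\Q)\subset H^1(Y,\Q)$$
is a Hodge substructure.

Let $C^0$ be the set of regular values of $p$. The space $L$ defines a local subsystem of $R^1p_*\Q$ on $C^0$. It extends to $C$, because its monodromy is the action of $\Pi_g$ on $N$. Let $\mathbb W$ be the sum of the isotypic components of $R^1p_*\Q|_{C^0}$ which meet this subsystem. By Deligne's semisimplicity theorem [De.71], $\mathbb W$ is a subvariation of Hodge structure, and it too extends to a local system on $C$.

The inclusion of $\mathbb W$ is a section of $R^1p_*\Q\otimes\mathbb W^\vee$ on $C^0$. By the local invariant cycle theorem [B.B.D.82, 6.2.9] it extends to a section on $C$. The map $H^2(C,\mathbb W^\vee)\to H^2(X',p^*\mathbb W^\vee)$ is injective, as one sees by multiplying by a power of a K\"ahler class and integrating over the fibers. So, by the Leray spectral sequence, our section comes from $H^1(X',p^*\mathbb W^\vee)$, that is, from a cocycle of $\pi_1(X')$.

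It follows that the natural homomorphism from $\pi_1(Y)$ to the fiber of $\mathbb W^\vee$ factors through $N$. Hence the fiber of $\mathbb W$ equals $L$, and the claim is proved.

So $L$ corresponds to a map from $Y$ to an abelian variety of dimension at most $1$. The fundamental groups of its fibers have trivial image in $N$. These fibers have codimension at most $2$ in $X'$, and therefore $\gd(X')\leq2$. \cqfd

\section{Deformation of the compact curves.}

\subsection{The extended forms.}\label{extended}

This section is occupied by the proof of the following theorem.

\begin{thm}\label{deform}
Let $\cX\to\D$ be a family over the disc whose fibers are projective threefolds. Assume that $\gd(X_0)=2$ and that the surface $\tilde S$ attached to $X_0$ carries a non zero $L^2$ holomorphic $2$-form. Then $\gd(X_t)\leq2$ for all $t$ near $0$.
\end{thm}

\parag{Notation}
Let $\tilde\cX$ be the universal cover of $\cX$. We denote by $\cH_t$ and by $\cH$ the spaces of $L^2$ holomorphic $2$-forms on $\tilde X_t$ and on $\tilde S$. In this section all differential forms on $\tilde\cX$, and the operator $d$, are relative to $\D$.

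\bigskip

For $\sigma\in\cH$ the form $f^*\sigma$ is holomorphic on $\tilde X_0$. If $\omega$ is a K\"ahler form of $X_0$ and $F$ is a general fiber of $f$, we have
$$\int_{\tilde X_0}f^*\sigma\wedge\overline{f^*\sigma}\wedge\omega=\int_F\omega\cdot\int_{\tilde S}\sigma\wedge\bar\sigma .$$
So we may regard $\cH$ as a subspace of $\cH_0$.

After shrinking $\D$, proposition \ref{extension} of the appendix associates to each $\sigma\in\cH_0$ a closed holomorphic $2$-form $\eta^\sigma$ on $\tilde\cX$ which extends $\sigma$. It depends linearly on $\sigma$, and the restrictions of these forms to $\tilde X_t$ are exactly the elements of $\cH_t$. Let $r\geq1$ be the maximal dimension of the space spanned by the values of the $\eta^\sigma$ at a point of $\tilde\cX$.

\begin{lemma}\label{rank}
Either $\gd(X_t)\leq2$ for all $t\in\D$, or there is a saturated invertible subsheaf $\cN\subset\Omega^1_{\tilde\cX/\D}$ whose local generators $\alpha$ satisfy
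$$\alpha\wedge d\alpha=0\qquad\text{and}\qquad\alpha\wedge\eta^\sigma=0\quad\text{for all }\sigma\in\cH_0.$$
\end{lemma}

\parag{Proof}
Proposition \ref{mass} i) excludes $r=3$.

Assume $r=1$. Fix $t$ and a non zero $\eta\in\cH_t$. Any other element of $\cH_t$ is of the form $h\eta$ with $h$ meromorphic, and closedness gives $dh\wedge\eta=0$. So, where $\eta$ does not vanish, the line $W_0\subset\cH_t^*$ is constant along the integral curves of the kernel of $\eta$. By lemma \ref{jets} these curves lie in compact analytic sets. Hence $\gd(X_t)\leq2$.

Assume $r=2$. In dimension three, a plane of $2$-covectors is the set of multiples of a $1$-covector, which is unique up to a scalar. So the $1$-forms $\alpha$ with $\alpha\wedge\eta^\sigma=0$ for all $\sigma$ form a saturated coherent subsheaf $\cN$ of rank one. It is reflexive, hence invertible. By proposition \ref{mass} ii), $\alpha\wedge d\alpha$ vanishes on the dense open set where the rank is $2$ and $\alpha\neq0$. So it vanishes everywhere. \cqfd

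\subsection{The foliated case.}

We now assume that we have a sheaf $\cN$ as in lemma \ref{rank}.

\begin{lemma}\label{regular}
There is a bidisc $B\subset\tilde S$, with coordinates $x,y$, such that:
\begin{enumerate}[i)]
\item $f:U:=f^{-1}(B)\to B$ is a proper submersion with connected fibers;
\item $\cN$ is a subbundle of $\Omega^1_{\tilde\cX/\D}$ near $U$, and $\cN|_U$ is generated by $dx$.
\end{enumerate}
\end{lemma}

\parag{Proof}
Choose $B$ satisfying i) on which some $\sigma_0\in\cH$ has no zero. Near $U$ the kernel of $\eta^{\sigma_0}$ is a regular foliation by curves, tangent to the fibers $\tilde X_t$. Its leaves in $U$ are the fibers of $f$. Take local coordinates $(x',y',z,t)$ in which this foliation is generated by $\partial_z$.

A generator $\alpha$ of $\cN$ vanishes on $\partial_z$, because $\alpha\wedge\eta^{\sigma_0}=0$. The relation $\alpha\wedge d\alpha=0$ then says that the line spanned by $\alpha$ does not depend on $z$. So $\cN$ is generated by a form $p\,dx'+q\,dy'$, where $p$ and $q$ are coprime functions of $(x',y',t)$.

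Their common zeros have dimension at most $1$ in the space of $(x',y',t)$. So the set where $\cN$ is not a subbundle meets $U$ in the preimage of a proper analytic subset of $B$, which we avoid by moving $B$. Then $\cN|_U$ is the pull-back of a line subbundle of $\Omega^1_B$. After a last shrinking it is generated by the differential of a coordinate. \cqfd

\begin{prop}\label{lifting}
For every $j\geq0$ the functions $x$ and $y$ lift to sections of $\cO_{\tilde\cX}/t^{j+1}$ on $U$, and $dx$ lifts to a section of $\cN/t^{j+1}\cN$ on $U$.
\end{prop}

\parag{Proof}
This is clear for $j=0$. Let $j\geq1$, and assume that we have liftings $x,y,\alpha$ modulo $t^j$. The map $(x,y,t)$ makes the corresponding infinitesimal neighbourhood of $U$ smooth and proper, with connected fibers, over $B\times\mathrm{Spec}\,\C[t]/t^j$.

Trivialize $\cN|_U$ by $dx$. The obstructions to lifting $x,y,\alpha$ one step further are three elements
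$$\theta_x,\ \theta_y,\ \lambda\ \in\ H^1(U,\cO)=H^0(B,R^1f_*\cO).$$
Let $\delta$ be the connecting homomorphism of the sequence
\begin{equation}\label{first}
0\to\cO_U\xrightarrow{\ t^j\ }\cN/t^{j+1}\cN\to\cN/t^j\cN\to0 .
\end{equation}
Let $\Phi\in\cO(B)[t]$ have constant term $\Phi_0$. Substituting local liftings of $x,y,\alpha$ in $\Phi\alpha$ gives
\begin{equation}\label{delta}
\delta(\Phi\alpha)=\theta_x\,\partial_x\Phi_0+\theta_y\,\partial_y\Phi_0+\lambda\,\Phi_0 .
\end{equation}
Suppose that $(\theta_x,\theta_y,\lambda)\neq0$. In a trivialization of the vector bundle $R^1f_*\cO$, one component of (\ref{delta}) is $\cL\Phi_0$ for a non zero operator $\cL=a\partial_x+b\partial_y+c$. We shall show that $\sigma\mapsto(\cL G_\sigma)(x_0,\cdot)$ has finite rank on $\cH$ for every $x_0$. This contradicts proposition \ref{pde}.

Fix $x_0$. Let $\Lambda\subset U$ be the surface $\{x=x_0\}$, and let $I$ be its ideal in $\cO_{\tilde\cX}$. Near each point of $\Lambda$, Frobenius' theorem gives a function $\tilde x$ extending $x$ such that $d\tilde x$ generates $\cN$. We have $I=(\tilde x-x_0,t)$.

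The closed sections of $\cN$ are the forms $h(\tilde x,t)\,d\tilde x$. So their classes in $\cN/I^{j+1}\cN$ form a local system $\mathbb T$ of finite dimensional vector spaces on $\Lambda$. As $\Lambda$ has the homotopy type of a compact curve, $H^1(\Lambda,\mathbb T)$ is finite dimensional.

Let $\sigma\in\cH$. The form $\eta^\sigma$ is closed and divisible by $d\tilde x$. By the Poincar\'e lemma along the leaves, it is locally the differential of a section of $\cN$. Two such primitives differ by a closed section of $\cN$. We obtain a class in $H^1(\Lambda,\mathbb T)$ which depends linearly on $\sigma$.

For $\sigma$ in a subspace $\cH'\subset\cH$ of finite codimension this class vanishes. The local primitives can then be corrected so as to define a section
$$w\in H^0(\Lambda,\cN/I^{j+1}\cN).$$

Since $I^{j+1}\cap(t^j)=t^jI$, the sequence (\ref{first}) maps onto the exact sequence
\begin{equation}\label{second}
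0\to\cO_\Lambda\xrightarrow{\ t^j\ }\cN/I^{j+1}\cN\to\cN/(I^{j+1}+(t^j))\cN\to0 .
\end{equation}
Through the generator $\alpha$, the last term is the structure sheaf of the preimage under $(x,y,t)$ of the subspace defined by the ideal $(x-x_0,t)^{j+1}+(t^j)$. Its sections come from that subspace, because $(x,y,t)$ is smooth and proper with connected fibers. So the image of $w$ in this term is the class of $\Phi\alpha$ for some $\Phi\in\cO(B)[t]$.

This class lifts to the middle term of (\ref{second}), so $\delta(\Phi\alpha)$ restricts to $0$ in $H^1(\Lambda,\cO)$. By (\ref{delta}) we get
$$(\cL\Phi_0)(x_0,\cdot)=0.$$
On the other hand, the primitives of $\sigma$ in $\cN|_U$ are locally the forms $(G_\sigma+h(x))\,dx$. Hence
$$\Phi_0\equiv G_\sigma+h(x)\pmod{(x-x_0)^{j+1}}$$
for some polynomial $h$. As $j+1\geq2$, it follows that
$$(\cL G_\sigma)(x_0,\cdot)=-h'(x_0)\,a(x_0,\cdot)-h(x_0)\,c(x_0,\cdot).$$
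So our map has rank at most $2$ on $\cH'$, and it has finite rank on $\cH$. This is the announced contradiction. The three obstructions therefore vanish, and the induction continues. \cqfd

\parag{Proof of theorem \ref{deform}}
By lemma \ref{rank} we may assume that we are in the foliated case. Let $F$ be the fiber of $f$ over the center of $B$, and let $R$ be the local ring at $F$ of the relative Douady space of $\tilde\cX$ over $\D$ [P.69].

The normal bundle of $F$ in $\tilde X_0$ is trivial of rank $2$, and $F$ moves in the family parametrized by $B$. So $R/tR=\C\{x,y\}$, and there is a surjection $\C\{x,y,t\}\to R$ compatible with this identification.

By proposition \ref{lifting}, for each $j$ the fibers of $f$ extend to a flat family over $B\times\mathrm{Spec}\,\C[t]/t^{j+1}$. This gives a $\C\{t\}$-homomorphism $R\to\C\{x,y\}[t]/t^{j+1}$ which is the identity modulo $t$. Its composition with our surjection has kernel $(t^{j+1})$. As this holds for all $j$, we conclude that $R=\C\{x,y,t\}$.

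The evaluation map of the universal family commutes with $t$ and is a local isomorphism along $F$ for $t=0$. So its image contains a neighbourhood of $F$ in $\tilde\cX$. For $t$ near $0$, a non empty open set of $\tilde X_t$ is thus covered by compact curves, and $\gd(X_t)\leq2$. \cqfd

\section{Invariance of the $\Gamma$-dimension.}

\subsection{Families of threefolds.}

\begin{thm}\label{main}
The $\Gamma$-dimension is constant in every family of compact K\"ahler threefolds.
\end{thm}

\parag{Proof}
We may assume that the base is a disc. By theorem \ref{known} iii) we may also assume that one fiber is of general type. Such a fiber is Moishezon and K\"ahler, hence projective.

Small deformations of a projective manifold of general type have the same plurigenera [K.21]. So the plurigenera of this fiber are the generic plurigenera of the family. By upper semicontinuity every fiber is of general type, and hence projective.

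By theorem \ref{known} i), it remains to treat the case where $\gd(X_t)\in\{2,3\}$ for all $t$ and where some fiber, say $X_0$, has $\gd(X_0)=2$. Apply proposition \ref{trichotomy} to $X_0$. Theorem \ref{deform} in case i), and proposition \ref{explicit} in cases ii) and iii), give $\gd(X_t)\leq2$ for $t$ near $0$. By theorem \ref{known} ii) the maximal value of $\gd(X_t)$ is then $2$. \cqfd

\parag{Remark}
In particular the condition $\gd=3$, which means that the fundamental group is generically large, is both open and closed in families of K\"ahler threefolds.

\subsection{Extension to higher dimension.}

\begin{thm}\label{higher}
In a projective family of any dimension, the $\Gamma$-dimension is constant as soon as one fiber has $\Gamma$-dimension at most $2$.
\end{thm}

\parag{Proof}
We may assume that the base is a disc. By theorems \ref{known} i) and \ref{main}, we may also assume that the fibers have dimension $n>3$ and that $\gd(X_0)=2$. Then $\gd(X_t)\geq2$ for all $t$. Suppose that $\gd(X_\tau)\geq3$ for some $\tau$.

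Replace the disc by a relatively compact one containing $0$ and $\tau$. Take $n-3$ sections of a high power of a relatively ample line bundle, and let $\mathcal Y$ be their common zero set. The restrictions of these sections to $X_0$ and to $X_\tau$ can be prescribed arbitrarily. We choose them so that:
\begin{itemize}
\item $Y_0$ is a general complete intersection threefold in $X_0$;
\item $Y_\tau$ is a smooth threefold through a very general point of $X_\tau$, at which the $\Gamma$-reduction of $X_\tau$ restricts to an immersion on $Y_\tau$.
\end{itemize}
Over the complement of a discrete set not containing $0$ and $\tau$, $\mathcal Y$ is a family of threefolds with connected base. By the Lefschetz theorem its fibers have the same fundamental group as the $X_t$.

The $\Gamma$-reduction of $X_0$ has positive dimensional fibers on $Y_0$, so $\gd(Y_0)\leq2$. A very general point of $Y_\tau$ is very general in $X_\tau$, and the $\Gamma$-reduction of $X_\tau$ is generically finite on $Y_\tau$. So $\gd(Y_\tau)=3$. This contradicts theorem \ref{main}. \cqfd

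\parag{Comment}
For projective families of fourfolds, the only possibility left open is a jump between the values $4$ and $3$. Our argument does not reach it. One reason is that the positivity of $c_1^2+c_2$ used in proposition \ref{trichotomy} has no analogue for a base of dimension three: there are threefolds of general type and maximal Albanese dimension with $\chi(\cO)=0$ [E.L.97].

\section{Appendix.}

\subsection{Square integrable forms in a family.}

We prove here the extension statement used in paragraph \ref{extended}. The argument does not require the Laplacian of the universal cover to have a spectral gap.

\begin{prop}\label{extension}
Let $\cX\to\D$ be a family of dimension $n\geq2$, and let $\cH_t$ be the space of $L^2$ holomorphic $2$-forms on $\tilde X_t$. After shrinking $\D$, there is a linear map $\sigma\mapsto\eta^\sigma$ from $\cH_0$ to the closed holomorphic relative $2$-forms on $\tilde\cX$ such that $\eta^\sigma|_{\tilde X_0}=\sigma$. For each $t$, the map $\sigma\mapsto\eta^\sigma|_{\tilde X_t}$ is a bijection from $\cH_0$ onto $\cH_t$.
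\end{prop}

\parag{Proof}
Choose a smooth trivialization $\cX\simeq X_0\times\D$ in which the discs $\{z\}\times\D$ are holomorphic, and K\"ahler forms $\omega_t$ depending smoothly on $t$ [V.02, chapter 9]. The bundles $\Lambda^{2,0}_t$ of forms of type $(2,0)$ on $X_t$ then depend holomorphically on $t$. For small $t$ let
$$\varepsilon_t:\Lambda^{2,0}_0\to\Lambda^{2,0}_t$$
be the inverse of the projection. It is holomorphic in $t$ for the uniform norm. We lift these data to $\tilde X_0$.

By $L^2$ Hodge theory [G.91], $\cH_t$ is the space of closed $L^2$ sections of $\Lambda^{2,0}_t$. Every $L^2$ form $\xi$ of degree $2$ on $\tilde X_0$ has an orthogonal decomposition
$$\xi=h(\xi)+e(\xi)+c(\xi),$$
where $h(\xi)$ is harmonic, and $e(\xi)$ and $c(\xi)$ are limits of compactly supported exact and coexact forms. The projector $h$ preserves types, and $\xi$ is closed if and only if $c(\xi)=0$.

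Put $Q(u,v):=\int u\wedge\bar v\wedge\omega_0^{n-2}$. The form $e(\xi)$ is $Q$-orthogonal to all closed $L^2$ forms. So, writing $h,e,c$ for the three components,
$$Q(\xi,\xi)=Q(h,h)+Q(h+e,c)+Q(c,\xi).$$
When $\xi$ has type $(2,0)$, the left hand side is a fixed positive multiple of $\|\xi\|^2$. We deduce
\begin{equation}\label{below}
\|\xi\|\leq C\,(\|h(\xi)\|+\|c(\xi)\|),
\end{equation}
where $C$ depends only on $n$.

Consider the bounded operators
$$A_t\xi:=\big(h(\varepsilon_t\xi)^{2,0},\ c(\varepsilon_t\xi)\big)$$
on the $L^2$ sections of $\Lambda^{2,0}_0$. They depend holomorphically on $t$. By (\ref{below}), $A_0$ is bounded below, and so is $A_t$ for small $t$. Hence
$$p_t:\cH_t\to\cH_0,\qquad p_t(\eta):=h(\eta)^{2,0},$$
is injective with closed range. It is equivariant under $\pi_1(X_0)$.

The constant in (\ref{below}) is the same for every fiber. So for small $t$ the same argument, with $0$ and $t$ exchanged, gives an equivariant bounded injection $\cH_0\to\cH_t$. The two spaces therefore have the same von Neumann dimension, which is finite [A.76]. It follows that $p_t$ is bijective.

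Let $L$ be a bounded left inverse of $A_0$. For small $t$ the operator $LA_t$ is invertible, and
$$p_t^{-1}(\sigma)=\varepsilon_t\,(LA_t)^{-1}L(\sigma,0).$$
This is a holomorphic function of $t$ with values in the $L^2$ forms. The resulting relative form $\eta^\sigma$ is holomorphic along the fibers $\tilde X_t$. In local holomorphic coordinates its coefficients are also holomorphic along the discs $\{z\}\times\D$. So $\eta^\sigma$ is holomorphic on $\tilde\cX$, and it has the required properties. \cqfd

\parag{References}
\begin{enumerate}
\item{[A.76]} Atiyah, M. F. \textit{Elliptic operators, discrete groups and von Neumann algebras}, Ast\'erisque 32--33 (1976), p. 43--72.
\item{[A.N.99]} Arapura, D. and Nori, M. \textit{Solvable fundamental groups of algebraic varieties and K\"ahler manifolds}, Compositio Math. 116 (1999), p. 173--188.
\item{[B.B.D.82]} Beilinson, A., Bernstein, J. and Deligne, P. \textit{Faisceaux pervers}, Ast\'erisque 100 (1982).
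\item{[Ca.94]} Campana, F. \textit{Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France 122 (1994), p. 255--284.
\item{[Ca.95]} Campana, F. \textit{Fundamental group and positivity of cotangent bundles of compact K\"ahler manifolds}, J. Algebraic Geom. 4 (1995), p. 487--502.
\item{[C.C.14]} Campana, F. and Claudon, B. \textit{Abelianity conjecture for special compact K\"ahler 3-folds}, Proc. Edinburgh Math. Soc. 57 (2014), p. 55--78.
\item{[Cat.91]} Catanese, F. \textit{Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}, Invent. Math. 104 (1991), p. 263--289.
\item{[Cat.03]} Catanese, F. \textit{Fibred K\"ahler and quasi-projective groups}, Adv. Geom. (2003), suppl., p. S13--S27.
\item{[Cl.07]} Claudon, B. \textit{Invariance of Gamma-dimension for projective families}, arXiv:0706.3318.
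\item{[Cl.10]} Claudon, B. \textit{Invariance de la $\Gamma$-dimension pour certaines familles k\"ahl\'eriennes de dimension 3}, Math. Z. 266 (2010), p. 265--284.
\item{[De.71]} Deligne, P. \textit{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), p. 5--57.
\item{[D.M.W.24]} Deng, Y., Mese, C. and Wang, B. \textit{Deformation openness of big fundamental groups and applications}, arXiv:2412.08636.
\item{[E.L.97]} Ein, L. and Lazarsfeld, R. \textit{Singularities of theta divisors and the birational geometry of irregular varieties}, J. Amer. Math. Soc. 10 (1997), p. 243--258.
\item{[F.84]} Fujita, T. \textit{Fractionally logarithmic canonical rings of algebraic surfaces}, J. Fac. Sci. Univ. Tokyo 30 (1984), p. 685--696.
\item{[G.91]} Gromov, M. \textit{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. 33 (1991), p. 263--292.
\item{[H.76]} Horikawa, E. \textit{On deformations of holomorphic maps III}, Math. Ann. 222 (1976), p. 275--282.
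\item{[Ka.97]} Katzarkov, L. \textit{Nilpotent groups and universal coverings of smooth projective varieties}, J. Differential Geom. 45 (1997), p. 336--348.
\item{[K.N.S.89]} Kobayashi, R., Nakamura, S. and Sakai, F. \textit{A numerical characterization of ball quotients for normal surfaces with branch loci}, Proc. Japan Acad. Ser. A 65 (1989), p. 238--241.
\item{[K.93]} Koll\'ar, J. \textit{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993), p. 177--215.
\item{[K.95]} Koll\'ar, J. \textit{Shafarevich maps and automorphic forms}, Princeton University Press (1995).
\item{[K.21]} Koll\'ar, J. \textit{Deformations of varieties of general type}, Milan J. Math. 89 (2021), p. 345--354.
\item{[L.R.Y.15]} Liu, K., Rao, S. and Yang, X. \textit{Quasi-isometry and deformations of Calabi--Yau manifolds}, Invent. Math. 199 (2015), p. 423--453.
\item{[N.R.98]} Napier, T. and Ramachandran, M. \textit{The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. 11 (1998), p. 375--396.
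\item{[O.K.R.02]} de Oliveira, B., Katzarkov, L. and Ramachandran, M. \textit{Deformations of large fundamental groups}, Geom. Funct. Anal. 12 (2002), p. 651--668.
\item{[OAI.26]} OpenAI. \textit{A surface counterexample to Shafarevich holomorphic convexity}, preprint (2026), github.com/openai/math.
\item{[P.69]} Pourcin, G. \textit{Th\'eor\`eme de Douady au-dessus de $S$}, Ann. Scuola Norm. Sup. Pisa 23 (1969), p. 451--459.
\item{[R.91]} Ran, Z. \textit{Stability of certain holomorphic maps}, J. Differential Geom. 34 (1991), p. 37--47.
\item{[V.02]} Voisin, C. \textit{Hodge theory and complex algebraic geometry I}, Cambridge University Press (2002).
\item{[W.14]} Wang, H. \textit{$L^2$-index formula for proper cocompact group actions}, J. Noncommut. Geom. 8 (2014), p. 393--432.
\end{enumerate}

\end{document}
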